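\documentclass[a4paper,abstracton]{scrartcl}

\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\prob}{\mathbb P}
\newcommand{\expe}{\mathbb E}
\newcommand{\cR}{\mathcal R}

\title{Automorphism breaking and the isomorphism problem for random colourings of locally finite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Two random colourings of a graph are isomorphic if they are related by an invertible measurable recolouring which commutes with all automorphisms. We study this relation on locally finite vertex-transitive graphs satisfying a uniform version of the infinite motion condition, under which random colourings are almost surely distinguishing. We prove that independent colourings of equal entropy are isomorphic, and that in the non-unimodular case all non-constant independent colourings are isomorphic. We also prove that every weakly dependent Markov colouring is isomorphic to an independent one. The latter result is of interest already for group translations: it shows that the Ising model on a Cayley graph of any infinite finitely generated group is isomorphic to a Bernoulli shift at all temperatures above the critical one. An example shows that infinite motion alone does not suffice for the first result.
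\end{abstract}

\section{Introduction}
\label{sec:intro}

A vertex colouring of a graph is \emph{distinguishing} if the identity is the only automorphism preserving it. A graph has \emph{infinite motion} if all its other automorphisms have infinite support. Tucker \cite{tucker} conjectured that connected, locally finite graphs with infinite motion have distinguishing $2$-colourings. This was proved by Babai \cite{babai} and extended to locally compact permutation groups by Lehner \cite{lehner22}. Earlier, Lehner \cite{lehner13} had conjectured that tossing a coin at each vertex almost surely produces such a colouring, and had verified this for many classes of graphs.

We do not address that conjecture here. Our subject is what can be done with a random colouring once it is known to break all automorphisms. Let $G$ be an infinite, connected, locally finite graph and let $\Gamma$ be a closed, vertex-transitive subgroup of $\Aut G$. Call two $\Gamma$-invariant random colourings \emph{isomorphic} if one is transformed into the other by an almost everywhere defined measurable bijection commuting with $\Gamma$. Such a bijection preserves stabilisers, so being almost surely distinguishing is an isomorphism invariant. Two questions arise.
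\begin{itemize}
\item If the vertices are coloured independently, is the isomorphism type determined by the entropy of the colour distribution?
\item If neighbouring colours interact weakly, is the colouring still isomorphic to an independent one?
\end{itemize}

Both questions are classical when $\Gamma$ is a group acting on its own Cayley graph, in which case independent colourings are known as Bernoulli shifts. The first was answered by Ornstein \cite{ornstein} for $\mathbb Z$ and by Ornstein and Weiss \cite{ow} for amenable groups. For arbitrary infinite groups it was answered by Bowen \cite{bowen12}, except for colourings with two colours, and then in full by Seward \cite{seward}. Seward's treatment of two colours relies on infinite cyclic or finite subgroups, which cut the vertex set into lines or blocks. These pieces need not be respected by the other automorphisms of the graph. Recolourings commuting with a non-discrete automorphism group have been studied by Ball \cite{ball} and by Meyerovitch and Spinka \cite{ms}, among others, mostly without requiring invertibility.

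For the second question there is a well developed theory on amenable groups, see \cite{ow,adams}. On non-amenable groups, weakly dependent colourings are known to be \emph{factors} of independent ones, see for instance \cite{hs}. But a factor of a Bernoulli shift need not be a Bernoulli shift, as shown by Popa \cite{popa}. To the best of our knowledge the question has remained open even for the high temperature Ising model on a free group. We refer to Bowen's survey \cite{bowen20} for background.

We answer both questions under the following hypothesis. Say that $\Gamma$ has \emph{uniformly infinite motion} if for each $\gamma\in\Gamma\setminus\{\id\}$ there is a finite, non-empty set $F$ of vertices such that $\gamma O\neq O$ for infinitely many orbits $O$ of the pointwise stabiliser $\Gamma_{(F)}$. This is a variant of a condition on suborbits used in \cite{lehner13}. It holds for every group acting on its Cayley graph. It also holds for the full automorphism group of regular trees, of primitive graphs, of Cartesian products of two infinite graphs, and of graphs of connectivity one.

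\begin{thm}
\label{thm:indep}
Assume that $\Gamma$ has uniformly infinite motion, and consider independent colourings of $G$ with finitely many colours.
\begin{enumerate}[label=(\alph*)]
\item Any two of them with the same entropy are isomorphic.
\item If $\Gamma$ is not unimodular, then any two of them with positive entropy are isomorphic.
\end{enumerate}
\end{thm}

If $\Gamma$ contains a sofic group acting regularly on the vertices, then isomorphic independent colourings have the same entropy by \cite{bowen10}. So in this case (a) is a complete classification.

Our main result concerns dependent colourings. The precise meaning of weak dependence is given in Section~\ref{sec:notions}. The essential requirements are the Markov property and a summable bound on the influence of distant vertices.

\begin{thm}
\label{thm:main}
If $\Gamma$ has uniformly infinite motion, then every weakly dependent colouring of $G$ is isomorphic to an independent colouring with finitely many colours.
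\end{thm}

\begin{cor}
\label{cor:models}
Assume that $\Gamma$ has uniformly infinite motion and that $G$ has degree $d$. Each of the following is isomorphic to an independent colouring:
\begin{itemize}
\item the ferromagnetic Ising model at any inverse temperature $\beta<\beta_c(G)$, with any constant external field,
\item the uniformly random proper $q$-colouring, for $q>2d$,
\item the hard-core model with fugacity $0<\lambda<1/(d-1)$.
\end{itemize}
In particular, on a Cayley graph of an infinite, finitely generated group these processes are isomorphic to Bernoulli shifts.
\end{cor}

The proofs rest on the observation that a distinguishing colouring lets the vertices agree on a partition of the graph into lines, along which Thouvenot's relative isomorphism theorem \cite{thouvenot} can be applied. For Cayley graphs this use of Thouvenot's theorem is due to Bowen \cite{bowen12}. We add two ingredients. First, we erase the colours of a sparse set of vertices without creating automorphisms. The erased information is traded for an independent distinguishing colouring, which itself selects the vertices to be erased. Second, we remove the dependence among the remaining colours one sparse set at a time. Each step borrows a small amount of independent randomness and returns at least as much.

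Section~\ref{sec:notions} fixes the terminology. Section~\ref{sec:stabiliser} deals with stabilisers of partially erased colourings, and Section~\ref{sec:extensions} with extensions of distinguishing colourings. The two theorems are proved in Section~\ref{sec:isomorphisms}. In Section~\ref{sec:examples} we check the hypotheses for concrete graphs and models, and we give a graph with infinite motion on which Theorem~\ref{thm:indep}(a) fails.

\section{Notions and notations}
\label{sec:notions}

Throughout, $G=(V,E)$ and $\Gamma$ are as in the introduction and $o$ is a fixed vertex. The group $\Gamma$ carries the permutation topology. Thus it is second countable, and the subgroups $\Gamma_{(F)}$ with $F$ finite and non-empty are compact and open and have finite orbits. We write $B_r(F)$ for the set of vertices at distance at most $r$ from $F$. A set is \emph{$r$-separated} if distinct members have distance greater than $r$. Logarithms and entropies are taken to base $2$.

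The group $\Gamma$ is \emph{unimodular} if $|\Gamma_uv|=|\Gamma_vu|$ for all vertices $u,v$. In general the map $\gamma\mapsto|\Gamma_o\gamma o|/|\Gamma_{\gamma o}o|$ is a homomorphism, namely the modular function up to inversion; see \cite[Section~8.2]{lp}. Its kernel $\Gamma^0$ is an open normal subgroup containing all vertex stabilisers, and we call the orbits of $\Gamma^0$ \emph{levels}. Note that $\Gamma^0$ is not compact. Otherwise $\Gamma$ would have a compact open normal subgroup, so it would be unimodular and equal to $\Gamma^0$, although it is transitive on an infinite set.

A \emph{random colouring} is a random map $W$ from $V$ to a standard Borel space whose law is $\Gamma$-invariant. A tuple of jointly invariant random colourings is again a random colouring. A \emph{factor} of $W$ is the image of $W$ under an equivariant Borel map. We write $W\cong W'$ if there is a measure preserving, equivariant Borel bijection between invariant sets of probability one. We call $W$ \emph{distinguishing} if its stabiliser in $\Gamma$ is almost surely trivial. We call it \emph{mixing} if $\prob[W\in A\cap\gamma B]\to\prob[W\in A]\prob[W\in B]$ for all Borel sets $A,B$ as $\gamma$ leaves every compact set. Mixing passes to factors and to independent products.

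A set of vertices, or any other structure on $V$, is \emph{$W$-definable} if it is an equivariant Borel function of $W$. The \emph{density} of a definable set $S$ is $\dens S=\prob[o\in S]$. The restriction $W|_S$ is regarded as a colouring of $V$ which is blank outside $S$.

An \emph{independent colouring} assigns independent, identically distributed colours to the vertices. Its \emph{entropy} is the Shannon entropy $H$ of the colour of $o$.

A random colouring $X$ with finitely many colours is \emph{weakly dependent} if it has the following three properties.
\begin{enumerate}[label=(W\arabic*)]
\item The conditional law $\kappa_v$ of $X_v$, given all other colours, is a function of the colours of the neighbours of $v$.
\item There are a colour, called \emph{black}, and $\varepsilon>0$ such that almost surely $\kappa_v(\text{black})\leq1-\varepsilon$, and $\kappa_v(\text{black})\geq\varepsilon$ whenever $v$ has no black neighbour.
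\item There is a $\Gamma$-invariant function $\alpha\colon V\times V\to[0,\infty)$ with $\sum_t\alpha(o,t)<\infty$ such that
\begin{equation}
\label{eq:influence}
\big\|\prob[X_s\in\cdot\mid X|_P=x]-\prob[X_s\in\cdot\mid X|_P=y]\big\|_{\mathrm{TV}}\leq\sum_{t\in P\colon x_t\neq y_t}\alpha(s,t)
\end{equation}
whenever $P$ is finite, $s\notin P$, and both $x$ and $y$ have positive probability.
\end{enumerate}
Every non-constant independent colouring with finitely many colours is weakly dependent, with $\alpha=0$.

A colouring of an arbitrary set $P\subseteq V$ is \emph{feasible} if each of its finite restrictions occurs in $X$ with positive probability.

\begin{lem}
\label{lem:basic}
Let $X$ be weakly dependent.
\begin{enumerate}[label=(\alph*)]
\item If $S$ is an independent set, then given $X|_{V\setminus S}$ the colours $X_v$, $v\in S$, are independent with laws $\kappa_v$.
\item Let $F$ be finite and let $A$ be an independent set with $B_1(A)\subseteq F$. Given $X|_{V\setminus F}$, the set of black vertices in $F$ equals $A$ with probability at least $\varepsilon^{2|F|}$.
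\item For infinite $P$, the conditional law of $X_s$ given $X|_P$ has an equivariant Borel version which satisfies \eqref{eq:influence} for all feasible $x,y$.
\item $X$ is mixing.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is immediate from (W1). For (b), note that resampling a colour $X_v$ with $v\in F$ from $\kappa_v$ preserves the conditional law of $X$. Resample the vertices of $F$ one after another, and then those of $A$ once more. By (W2), with probability at least $\varepsilon^{2|F|}$ the first round produces no black vertex and the second produces only black vertices.

For (c), let $x$ be feasible and let $F\subseteq F'\subseteq P$ be finite. The law of $X_s$ given $x|_F$ is an average of its laws given feasible extensions of $x|_F$ to $F'$. By (W3) it therefore differs by at most $\sum_{t\in P\setminus F}\alpha(s,t)$ from the law given $x|_{F'}$. So these laws converge as $F$ increases to $P$. The limit satisfies \eqref{eq:influence}, and it is a version of the conditional law by martingale convergence.

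For (d), let $F,F'$ be disjoint finite sets. Couple the laws of $X|_{F'}$ under two feasible colourings of $F$ one vertex at a time. By (W3) they differ by at most $\sum_{s\in F'}\sum_{t\in F}\alpha(s,t)$. This tends to $0$ as $F'$ is translated away from $F$.
\end{proof}

\section{Stabilisers of partially erased colourings}
\label{sec:stabiliser}

In this section $\Gamma$ has uniformly infinite motion. We look for vertices whose colours can be erased so that two things remain true: the erased vertices can be recognised, and there is no non-trivial automorphism. Marker patterns of this kind go back to Keane and Smorodinsky \cite{ks}, and a similar selection rule for point processes appears in \cite{hls}.

Let $R$ be an integer and let $A\subseteq B_R(o)\setminus B_1(o)$. A vertex $v$ is a \emph{centre} of a colouring if, for some $\gamma\in\Gamma$ with $\gamma o=v$, the black vertices in $B_R(v)\setminus\{v\}$ are exactly those of $\gamma A$.

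\begin{lem}
\label{lem:marker}
There are $R\geq1$ and an independent set $A\subseteq B_R(o)\setminus B_1(o)$ with $|A|\geq2$ such that the centres of every colouring form an $R$-separated set.
\end{lem}

\begin{proof}
Let $A_0$ be a maximal independent subset of $B_6(o)\setminus B_1(o)$. The set of all $\gamma$ with $1\leq d(o,\gamma o)\leq12$ is compact. Hence it is covered by finitely many cosets $\gamma_iU_i$, where $U_i$ is a compact open subgroup having infinitely many orbits which are not preserved by $\gamma_i$. Choose one such orbit $O_i$ for each $i$, in such a way that the sets $O_i\cup\gamma_iO_i$ are at distance more than $5$ from each other and from $B_6(o)$. Pick $z_i\in O_i\setminus\gamma_iO_i$ and let $A$ consist of $A_0$ and the vertices $z_i$. Choose $R\geq12$ such that $B_R(o)$ contains all sets $O_i\cup\gamma_iO_i$.

Suppose that two centres have distance $n$ with $1\leq n\leq R$. After applying an element of $\Gamma$, we may assume that they are $o$ and $\gamma o$, witnessed by $\id$ and $\gamma$. Then
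\begin{equation}
\label{eq:overlap}
\gamma A\cap(B_R(o)\setminus\{o\})\subseteq A.
\end{equation}
If $n\leq12$, then $\gamma\in\gamma_iU_i$ for some $i$. So $\gamma z_i$ lies in $\gamma_iO_i$, which is a subset of $B_R(o)\setminus\{o\}$ disjoint from $A$. This contradicts \eqref{eq:overlap}.

If $n>12$, consider the vertices at distance $3$ and $6$ from $\gamma o$ on a shortest path to $o$. By the maximality of $A_0$, each of them is within distance $1$ of $\gamma A_0$. This gives two distinct vertices of $\gamma A_0$ at distance at most $5$ from each other, both in $B_R(o)\setminus B_6(o)$. By \eqref{eq:overlap} both are among the $z_i$, which is impossible. The same argument shows that $|A_0|\geq2$.
\end{proof}

We fix $R$ and $A$ as in the lemma, and record the following consequence.
\begin{itemize}
\item[$(*)$] Changing the colours of any set of centres does not change the set of centres.
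\end{itemize}
Indeed, no centre lies in the punctured $R$-ball around another, so all centres remain centres. By the lemma, other vertices within distance $R$ of a centre therefore remain non-centres. For all remaining vertices the $R$-ball is unchanged.

For a random colouring $X$, let $C$ be its set of centres, and let $X^*$ be obtained from $X$ by giving all centres a new colour $*$. The next proof adapts an argument about suborbits from \cite{lehner13}.

\begin{lem}
\label{lem:free}
If $X$ is weakly dependent, then $X^*$ is distinguishing, and hence so is $X$.
\end{lem}

\begin{proof}
The set $\Gamma\setminus\{\id\}$ is covered by countably many cosets $\gamma U$, where $U$ is a compact open subgroup having infinitely many orbits not preserved by $\gamma$. It suffices to show that almost surely no element of one such coset preserves $X^*$.

Choose $U$-orbits $O_1,O_2,\dots$ and vertices $z_i\in O_i\setminus\gamma O_i$ inductively, so that $F_i=B_{2R}(z_i)$ is disjoint from $B_R(O_j\cup\gamma O_j)$ for all $j<i$. Let $E_i$ be the event that $X^*$ has equally many black vertices in $O_i$ and in $\gamma O_i$. Every element of $\gamma U$ maps $O_i$ to $\gamma O_i$. So if one of them preserves $X^*$, then all events $E_i$ occur.

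Condition on $X|_{V\setminus F_i}$, which determines $E_1,\dots,E_{i-1}$. Compare the two cases in which the set of black vertices of $X$ in $F_i$ is $\emptyset$ or $\{z_i\}$. In both cases there is no centre in $B_R(z_i)$, because $|A|\geq2$. The centres outside $B_R(z_i)$ are the same in both cases. Hence the two sets of black vertices of $X^*$ differ exactly in $z_i$, and $E_i$ fails in at least one of the cases. Lemma~\ref{lem:basic}(b) now gives
\[
\prob[E_i\mid X|_{V\setminus F_i}]\leq1-\varepsilon^{2|B_{2R}(o)|}.
\]
Thus $\prob[\bigcap_iE_i]=0$. Finally, every automorphism preserving $X$ also preserves $X^*$.
\end{proof}

\section{Extensions of distinguishing colourings}
\label{sec:extensions}

In this section $W$ is a mixing, distinguishing random colouring. Let $\cR$ be the quotient of the Borel set of colourings with trivial stabiliser by the compact group $\Gamma_o$. This is a standard Borel space. For such a colouring $w$ and a vertex $v=\gamma o$, let $[w,v]\in\cR$ be the class of $\gamma^{-1}w$. As $w$ has trivial stabiliser, the map $v\mapsto[w,v]$ is injective. The images of these maps are the classes of a countable Borel equivalence relation on $\cR$.

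Let $\mu$ be the law of $[W,o]$, which is also the law of $[W,v]$ for every $v$. Borel subsets of $\cR$ correspond to $W$-definable sets, and $\mu$ corresponds to density. The measure $\mu$ has no atoms. Indeed, an atom would be a $\Gamma_o$-orbit of colourings of positive probability, and this orbit has infinitely many disjoint translates.

We need one instance of the mass transport principle. Let $\varphi\colon S\to S'$ be a definable bijection between definable sets, such that each pair $(v,\varphi v)$ lies in the $\Gamma$-orbit of $(o,u)$. With $\theta=\prob[o\in S,\ \varphi o=u]$, counting the pairs of this orbit which start or end in $o$ gives
\begin{equation}
\label{eq:mtp}
\dens S=|\Gamma_ou|\,\theta,\qquad\dens S'=|\Gamma_uo|\,\theta.
\end{equation}

\begin{lem}
\label{lem:definable}
\begin{enumerate}[label=(\alph*)]
\item There is a $W$-definable linear order on $V$.
\item For every $r$, the set $V$ can be partitioned into $|B_r(o)|$ definable $r$-separated sets.
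\item Every definable set has definable subsets of every smaller density.
\item There is an ergodic, aperiodic, $\mu$-preserving transformation $\tau$ of $\cR$ of finite entropy which maps almost every point into its own equivalence class.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), embed $\cR$ in $[0,1]$. For (b), join $[w,u]$ and $[w,v]$ if $1\leq d(u,v)\leq r$. This is a Borel graph of degree $|B_r(o)|-1$, so it has a proper Borel colouring with $|B_r(o)|$ colours \cite[Proposition~4.6]{kst}. Part (c) holds because $\mu$ has no atoms.

For (d), consider the subrelation which relates $[w,u]$ and $[w,v]$ when $u$ and $v$ lie in the same level. It preserves $\mu$ by \eqref{eq:mtp}. It is ergodic, because an invariant set gives a $\Gamma^0$-invariant event, $\Gamma^0$ is not compact, and $W$ is mixing. An ergodic measure preserving relation on a non-atomic space contains the orbit relation of an ergodic transformation. By Dye's theorem, this orbit relation is also generated by a transformation isomorphic to the dyadic odometer, which has entropy $0$. For both facts see \cite[Section~3]{kechris}.
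\end{proof}

The transformation $\tau$ yields a definable permutation $\tau_W$ of $V$, given by $[W,\tau_Wv]=\tau[W,v]$. All its cycles are infinite. Along these cycles we will apply two classical results. One is Ornstein's theorem that Bernoulli shifts over $\mathbb Z$ with countable alphabets and equal entropy are isomorphic \cite{ornstein,ornsteinbook}. The other is the following case of Thouvenot's relative isomorphism theorem \cite{thouvenot}; see also \cite{kieffer}. A conditionally independent process is trivially relatively very weak Bernoulli, so the general theorem applies to it.

\begin{thm}
\label{thm:thouvenot}
Let $\tau$ be an ergodic, aperiodic transformation of $(\cR,\mu)$ of finite entropy. Let $(\nu_r)_{r\in\cR}$ be a measurable family of probability measures on a finite set $K$. Equip $\cR\times K^{\mathbb Z}$ with the measure under which $r$ has law $\mu$ and, given $r$, the coordinates are independent with laws $\nu_{\tau^nr}$. Then $\tau\times\mathrm{shift}$ is isomorphic, by a map fixing the first coordinate, to the product of $\tau$ and a Bernoulli shift of entropy $\int H(\nu_r)\,d\mu(r)$. {\hfill\qedsymbol}
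\end{thm}

For $0\leq h<\infty$ let $T_h$ denote an independent colouring of entropy $h$. When it appears in a tuple, it is independent of all other entries. Suppose that $W$ is a factor of $W'$. We call $W'$ a \emph{Bernoulli extension of $W$ of entropy $h$} if there is an isomorphism $W'\cong(W,T_h)$ whose first component is the given factor map. Such an extension is again mixing and distinguishing.

\begin{lem}
\label{lem:relative}
\begin{enumerate}[label=(\alph*)]
\item Any two choices of $T_h$ give colourings $(W,T_h)$ which are isomorphic by a map fixing $W$. In particular $(W,T_a,T_b)\cong(W,T_{a+b})$.
\item Let $(W,Z)$ be a random colouring, where $Z$ has finitely many colours which are conditionally independent given $W$. Then $(W,Z)$ is a Bernoulli extension of $W$ of entropy $H(Z_o\mid W)$.
\item Let $W_0=W$, and for $n\geq1$ let $W_n$ be a Bernoulli extension of $W_{n-1}$ of entropy $h_n$. If $h=\sum h_n$ is finite, then $(W_0,W_1,\dots)$ is a Bernoulli extension of $W$ of entropy $h$.
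\end{enumerate}
\end{lem}

\begin{proof}
In (b), invariance shows that the conditional law of $Z_v$ has the form $\nu_{[W,v]}$. So for each vertex $v$, the pair $([W,v],(Z_{\tau_W^nv})_{n\in\mathbb Z})$ has the law described in Theorem~\ref{thm:thouvenot}. Apply the isomorphism from that theorem on each cycle of $\tau_W$. The result does not depend on the starting point $v$ in the cycle, and the resulting recolouring is equivariant and invertible. Given $W$, different cycles are coloured independently, and each of them receives independent colours with one fixed distribution. Hence the new colouring is an independent colouring, and it is independent of $W$.

Part (a) follows in the same way from Ornstein's theorem.

In (c), write $W_n\cong(W_{n-1},T_{h_n})$. The colourings $W,T_{h_1},T_{h_2},\dots$ obtained in this way are mutually independent, and together they determine all $W_n$. The tuple $(T_{h_1},T_{h_2},\dots)$ is an independent colouring of entropy $h$. Its colour distribution is purely atomic because $h$ is finite.
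\end{proof}

\begin{lem}
\label{lem:nonunimodular}
If $\Gamma$ is not unimodular, then $(W,T_s)\cong(W,T_t)$ for all $s,t>0$.
\end{lem}

\begin{proof}
Choose $u$ with $\lambda=|\Gamma_uo|/|\Gamma_ou|>1$. Let $S$ be a definable, $2d(o,u)$-separated set of positive density. Map each $v\in S$ to the least vertex $v'$, in a definable order, for which $(v,v')$ lies in the orbit of $(o,u)$. This is a definable bijection onto a set $S'$, and $\dens S'=\lambda\dens S$ by \eqref{eq:mtp}.

Let $a>0$ and colour $S$ independently, with entropy $a/\dens S$ at each vertex. By Lemma~\ref{lem:relative}(b) this gives a Bernoulli extension of $W$ of entropy $a$. Moving the colours to $S'$ shows that it is also one of entropy $\lambda a$.

Now let $s<t\leq\lambda s$ and put $a=(t-s)/(\lambda-1)\leq s$. Then
\[
(W,T_s)\cong(W,T_{s-a},T_a)\cong(W,T_{s-a},T_{\lambda a})\cong(W,T_t).
\]
Finitely many such steps connect any two positive numbers.
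\end{proof}

\section{Isomorphisms between random colourings}
\label{sec:isomorphisms}

In this section $\Gamma$ has uniformly infinite motion. We first show that a weakly dependent colouring splits off an independent $2$-colouring, together with a reserve of further independent randomness.

\begin{prp}
\label{prp:split}
Let $X$ be weakly dependent. There is $h_0>0$ with the following property. Let $D$ be an independent $2$-colouring with entropy $0<H(D_o)\leq h_0$, independent of $X$. Then there are a $D$-definable set $S$ and a number $t>0$ such that
\[
X\cong(D,X|_{V\setminus S},T_t)\qquad\text{and}\qquad H(D_o)+t=\dens S\cdot\expe H(\kappa_o).
\]
\end{prp}

\begin{proof}
Put
\[
\eta=\expe[1_{o\in C}H(\kappa_o)],\qquad\eta'=\expe[1_{o\notin C}H(\kappa_o)].
\]
By Lemma~\ref{lem:basic}(b), with positive probability $o$ is a centre, and with positive probability $B_R(o)$ contains no black vertex. In the latter case $o$ is not a centre. In both cases $o$ has no black neighbour, so $H(\kappa_o)>0$ by (W2). Thus $\eta,\eta'>0$. Let $h_0=\eta/|B_R(o)|$.

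The colourings $X^*$ and $D$ are mixing, and they are distinguishing by Lemma~\ref{lem:free}. By Lemma~\ref{lem:definable}(b) and (c) there is a $D$-definable, $R$-separated set $S$ of density
\[
\sigma=H(D_o)/\eta.
\]
Let $X'$ be obtained from $X$ by giving the colour $*$ to the vertices of $C\cap S$ only. By $(*)$, the set $C$ can be read off from $X'$, so $X^*$ is a factor of $X'$. We will show that
\begin{equation}
\label{eq:twoiso}
X\cong(D,X')\cong(D,X|_{V\setminus S},T_{\sigma\eta'}),
\end{equation}
which proves the proposition with $t=\sigma\eta'$.

We claim that, given $X^*$, the colours of the centres are independent with laws $\kappa_v$. Let $F$ be finite and $R$-separated. The event $F\subseteq C$ is determined by $X|_{V\setminus F}$. On this event $X^*$ is also determined by $X|_{V\setminus F}$, by $(*)$. So the claim follows from Lemma~\ref{lem:basic}(a); note that $X^*$ determines $\kappa_v$ for every centre $v$.

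By Lemma~\ref{lem:relative}(b), $X$ is therefore a Bernoulli extension of $X^*$ of entropy $\eta$. Likewise $(D,X')$ arises from $(D,X^*)$ by revealing the colours on $C\setminus S$. Since $D$ is independent of $X$, this is a Bernoulli extension of entropy $(1-\sigma)\eta$. Moreover $(D,X^*)$ is a Bernoulli extension of $X^*$ of entropy $H(D_o)=\sigma\eta$. Thus both $X$ and $(D,X')$ are isomorphic to $(X^*,T_\eta)$. This is the first isomorphism in \eqref{eq:twoiso}.

Since $S$ is $R$-separated, the set $C\cap S$ is determined by $(D,X|_{V\setminus S})$. So $(D,X')$ arises from $(D,X|_{V\setminus S})$ by revealing the colours on $S\setminus C$. These are conditionally independent by Lemma~\ref{lem:basic}(a), and their conditional entropy per vertex is $\sigma\eta'$. Lemma~\ref{lem:relative}(b) gives the second isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:indep}]
Colourings of entropy $0$ are constant, so let $X$ be an independent colouring of entropy $h>0$. Apply Proposition~\ref{prp:split}, noting that $H(\kappa_o)=h$. By Lemma~\ref{lem:relative}(b), $(D,X|_{V\setminus S})$ is a Bernoulli extension of $D$ of entropy $(1-\dens S)h$. Hence
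\[
X\cong(D,T_{h-H(D_o)}),\qquad h-H(D_o)\geq t>0.
\]
This holds for every $D$ of sufficiently small positive entropy, so the same $D$ can be used for two given colourings. Part (a) now follows from Lemma~\ref{lem:relative}(a), and part (b) from Lemma~\ref{lem:nonunimodular}.
\end{proof}

For a dependent colouring we still have to deal with $X|_{V\setminus S}$. We encode the colours on a sparse set by independent uniform random variables, using Rosenblatt's transformation \cite{rosenblatt} along an invariant order. Invariant orders have been used to compute entropies of Gibbs measures, for instance in \cite{ap}. Uniform variables have infinite entropy, so we keep only as many binary digits as are needed to recover the colours, as in the sampling algorithms of \cite{ky,hh}. The point of the next proof is that the digits revealed in each round are conditionally independent, both when the encoded colours are unknown and when they are known.

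\begin{lem}
\label{lem:digits}
Let $X$ be weakly dependent with $k$ colours, and let $D$ be a mixing, distinguishing random colouring independent of $X$. Let $P$ and $S$ be disjoint $D$-definable sets such that
\[
\sum_{t\in S\setminus\{s\}}\alpha(s,t)\leq\frac1{2k}\qquad\text{for all }s\in S.
\]
Then there are numbers $0\leq h'\leq h\leq(4k+2)\dens S$ with
\[
(D,X|_{P\cup S},T_{h'})\cong(D,X|_P,T_h).
\]
\end{lem}

\begin{proof}
Write $W=(D,X|_P)$ and $W'=(D,X|_{P\cup S})$. Both are mixing and distinguishing. Denote the colours by $0,\dots,k-1$ and fix a $D$-definable linear order on $V$. For $s\in S$ let $P_s=P\cup\{t\in S\mid t<s\}$. For a feasible colouring $x$ of $P_s$ and $0\leq j\leq k$, let $\pi_s(j,x)$ be the conditional probability that $X_s<j$ given that $X$ agrees with $x$ on $P_s$. Here $P_s$ is treated as a fixed set, and we use the version from Lemma~\ref{lem:basic}(c). Abbreviate $\pi_s(j)=\pi_s(j,X|_{P_s})$.

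\emph{Uniform variables.} Let $(\xi_v)_{v\in V}$ be independent uniform variables in $[0,1)$, independent of $(D,X)$. For $s\in S$ put
\[
U_s=\pi_s(X_s)+\xi_s\big(\pi_s(X_s+1)-\pi_s(X_s)\big).
\]
These variables have two properties.
\begin{enumerate}[label=(\roman*)]
\item Given $D$, the variable $U_s$ is uniform in $[0,1)$ and independent of $X|_{P_s}$ and $(\xi_t)_{t<s}$. These data determine all $U_t$ with $t<s$. Applying this to the largest element of each finite subset of $S$, we see that given $W$ the variables $U_s$ are independent and uniform.
\item Given $W'$, the variables $U_s$ are independent, each being uniform in an interval determined by $W'$.
\end{enumerate}

\emph{Revealing digits.} We define sets $S=A_1\supseteq A_2\supseteq\cdots$. In round $n$ we reveal the $n$-th binary digit of $U_s$ for every $s\in A_n$. Let $W_n$ consist of $W$ and all digits revealed in the first $n$ rounds, so $W_0=W$. We will ensure that $W_{n-1}$ determines both $A_n$ and $X|_{S\setminus A_n}$.

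After round $n$, for each $s\in A_n$ we know a closed dyadic interval $I_n(s)$ of length $2^{-n}$ containing $U_s$. For $1\leq j\leq k-1$, let $J_n(s,j)$ be the smallest closed interval containing $\pi_s(j,x)$ for all feasible colourings $x$ of $P_s$ which agree with $X$ outside $A_n$. This interval is determined by $W_{n-1}$ and contains $\pi_s(j)$. By \eqref{eq:influence} its length is at most
\[
\ell_n(s)=\sum_{t\in A_n,\ t<s}\alpha(s,t).
\]
Let $A_{n+1}$ be the set of all $s\in A_n$ for which $I_n(s)$ meets one of the intervals $J_n(s,j)$. For every other $s\in A_n$ we know on which side of each $\pi_s(j)$ the number $U_s$ lies, and thus we know $X_s$. This completes the construction, all of which is equivariant.

\emph{Counting digits.} By induction on $n$, whether $t\in A_n$ depends only on $D$, $X|_{P_t}$, $X_t$ and $(\xi_r)_{r\leq t}$. Hence $\ell_n(s)$ and the intervals $J_n(s,j)$ are determined by $D$, $X|_{P_s}$ and $(\xi_t)_{t<s}$. If $s\in A_{n+1}$, then $U_s$ is within $2^{-n}$ of one of these intervals. So (i) implies
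\[
\prob[s\in A_{n+1}\mid D]\leq k\big(2\cdot2^{-n}+\expe[\ell_n(s)\mid D]\big)\qquad\text{for }s\in S.
\]
Let $a_n$ be the essential supremum of $\prob[o\in A_n\mid D]$. By invariance, $a_n$ bounds the corresponding probability at every vertex. The assumption on $S$ gives
\[
a_1\leq1,\qquad a_{n+1}\leq2k\cdot2^{-n}+\tfrac12a_n,
\]
and hence $\sum_na_n\leq4k+2$. Consequently
\[
h:=\sum_{n\geq1}\dens A_n\leq(4k+2)\dens S.
\]
In particular, almost surely every vertex lies in only finitely many sets $A_n$. So $W_\infty=(W_0,W_1,\dots)$ determines $X|_S$, and $W'$ is a factor of $W_\infty$.

\emph{Two descriptions of $W_\infty$.} Condition on $W$ and on the first $n-1$ digits of all $U_s$. By (i), the $n$-th digits are then independent and unbiased. The set $A_n$ is determined by $W_{n-1}$, which is part of this conditioning. So the digits revealed in round $n$ are also independent and unbiased given $W_{n-1}$. By Lemma~\ref{lem:relative}(b), $W_n$ is a Bernoulli extension of $W_{n-1}$ of entropy $\dens A_n$. By Lemma~\ref{lem:relative}(c),
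\[
W_\infty\cong(W,T_h).
\]

Now condition on $W'$ and on the first $n-1$ digits of all $U_s$. By (ii), the $n$-th digits are again independent. The law of the one at $s$ depends only on $W'$ and on the first $n-1$ digits of $U_s$. For $s\in A_n$, those digits have already been revealed. So the digits revealed in round $n$ are independent given $(W',W_{n-1})$, and each has conditional entropy at most $1$. Thus $(W',W_n)$ is a Bernoulli extension of $(W',W_{n-1})$ of entropy at most $\dens A_n$. Since $W_0$ is a factor of $W'$, Lemma~\ref{lem:relative}(c) gives
\[
W_\infty\cong(W',W_\infty)\cong(W',T_{h'})
\]
for some $h'\leq h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X$ be weakly dependent with $k$ colours. Choose $D$, $S$ and $t>0$ as in Proposition~\ref{prp:split}. Choose $r$ such that
\[
\sum_{v\notin B_r(o)}\alpha(o,v)\leq\frac1{2k}.
\]
By Lemma~\ref{lem:definable}(b) and (c), we can partition $V\setminus S$ into finitely many $D$-definable, $r$-separated sets $S_1,\dots,S_m$, each of density at most $t/(4k+2)$. Let $Y_j=(D,X|_{S_1\cup\dots\cup S_j})$, so that $Y_0$ is just $D$.

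We show by downward induction on $j$ that $X\cong(Y_j,T_{t_j})$ for some $t_j\geq t$. For $j=m$ this is Proposition~\ref{prp:split}. Assume it for some $j\geq1$. Lemma~\ref{lem:digits}, applied to the sets $S_1\cup\dots\cup S_{j-1}$ and $S_j$, gives $h'\leq h\leq t$ with $(Y_j,T_{h'})\cong(Y_{j-1},T_h)$. Using Lemma~\ref{lem:relative}(a) twice we obtain
\[
X\cong(Y_j,T_{h'},T_{t_j-h'})\cong(Y_{j-1},T_h,T_{t_j-h'})\cong(Y_{j-1},T_{t_j-h'+h}).
\]
Since $h\geq h'$, this completes the induction.

Thus $X\cong(D,T_{t_0})$, which is an independent colouring. By Lemma~\ref{lem:relative}(a) we may choose $T_{t_0}$ with finitely many colours.
\end{proof}

\section{Classes of graphs and colourings}
\label{sec:examples}

\subsection{Uniformly infinite motion}

A graph satisfies the \emph{distinct spheres condition} of Smith, Tucker and Watkins \cite{stw} if it has a vertex $v_0$ with the following property. Whenever $x\neq y$ have the same distance from $v_0$, the spheres $S_x(n)$ and $S_y(n)$ of radius $n$ around them differ for infinitely many $n$. In a vertex-transitive graph, any vertex can serve as $v_0$. By \cite{stw}, the condition holds for leafless trees, primitive graphs, Cartesian products of two infinite factors, and vertex-transitive graphs of connectivity one.

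\begin{prp}
\label{prp:classes}
The group $\Gamma$ has uniformly infinite motion in each of the following cases:
\begin{enumerate}[label=(\alph*)]
\item $\Gamma$ has finite vertex stabilisers and infinite motion, for instance if it acts regularly,
\item $G$ satisfies the distinct spheres condition.
\end{enumerate}
\end{prp}

\begin{proof}
In case (a), choose $F$ with $\Gamma_{(F)}=\{\id\}$. The orbits of this group are single vertices.

In case (b), let $\gamma\neq\id$. It suffices to find a vertex $x$ with $\gamma S_x(n)\neq S_x(n)$ for infinitely many $n$, because each sphere around $x$ is a union of $\Gamma_x$-orbits. Suppose that there is no such vertex. Then the distinct spheres condition shows that $d(v,x)=d(v,\gamma x)$ implies $\gamma x=x$, for all vertices $v$ and $x$. Since $\gamma$ preserves all large spheres around $o$, it follows that $\gamma$ fixes some vertex $v$. Then $d(v,x)=d(v,\gamma x)$ for every $x$, so $\gamma=\id$, a contradiction.
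\end{proof}

For example, Theorem~\ref{thm:indep}(a) applies to the full automorphism group of a regular tree of degree at least $3$. Theorem~\ref{thm:indep}(b) applies to the stabiliser of an end of that tree, which is transitive and not unimodular.

\subsection{Weakly dependent colourings}

\begin{proof}[Proof of Corollary~\ref{cor:models}]
We check that the three models are weakly dependent. Property (W1) holds by definition. Property (W2) holds with a spin value, one of the $q$ colours, and the occupied state, respectively, in the role of black. It remains to verify (W3).

Let $c(s,t)$ be the largest change of $\kappa_s$ in total variation which can be caused by changing the colour of $t$. Suppose that $\sum_tc(s,t)<1$. Then Dobrushin's uniqueness and comparison theorems \cite[Theorems~8.7 and~8.20]{georgii} show that the Gibbs measure is unique, hence $\Gamma$-invariant, and that \eqref{eq:influence} holds for the matrix $\alpha=\sum_{n\geq1}c^n$. This matrix has finite row sums. For adjacent $s,t$ we have $c(s,t)\leq1/(q-d)$ for proper colourings and $c(s,t)\leq\lambda/(1+\lambda)$ for the hard-core model. This covers the stated ranges of $q$ and $\lambda$.

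For the Ising model we use the inequality of Ding, Song and Sun \cite{dss}. On a finite ferromagnet, let $\langle\cdot\rangle_g$ denote expectation in the external field $g$. The inequality states that
\[
\langle\sigma_s\rangle_{g+f}-\langle\sigma_s\rangle_{g-f}\leq\langle\sigma_s\rangle_f-\langle\sigma_s\rangle_{-f}
\]
for all fields $g$ and $f\geq0$. Infinite values are allowed, as long as $g$ and $f$ are not both infinite at the same vertex. Let $f$ be infinite at $t$ and zero elsewhere, and let $g$ include any boundary condition and any other fixed spins. It follows that changing the fixed spin at $t$ changes the law of $\sigma_s$ by at most $\langle\sigma_s\sigma_t\rangle_0$ in total variation.

Now change the fixed spins one at a time and pass to infinite volume. We obtain \eqref{eq:influence} with $\alpha(s,t)$ equal to the two-point function in zero field. For $\beta<\beta_c(G)$ this function is summable on every transitive graph, by the sharpness of the phase transition \cite{abf,dct}. The same estimate shows that the Gibbs measure is unique.

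Theorem~\ref{thm:main} now applies. The last assertion of the corollary follows from Proposition~\ref{prp:classes}(a).
\end{proof}

\subsection{Infinite motion is not enough}

The following example applies the construction of Cai, F\"urer and Immerman \cite{cfi} to a tree.

\begin{prp}
\label{prp:example}
There is a connected, $6$-regular, vertex-transitive graph $G$ with infinite motion which has two independent colourings of entropy $1$ that are not isomorphic with respect to $\Aut G$.
\end{prp}

\begin{proof}
Let $T$ be the $3$-regular tree. The vertices of $G$ are the pairs $(v,a)$, where $v$ is a vertex of $T$ and $a$ is a set of evenly many edges at $v$. The four pairs with first entry $v$ form the \emph{fibre} of $v$. Join $(v,a)$ and $(w,b)$ if $vw$ is an edge of $T$ which lies in both or in neither of $a$ and $b$. This graph is connected and $6$-regular.

Let $Z$ be a set of edges of $T$ such that, for every $v$, the set $Z_v$ of its edges at $v$ has even size. Then $(v,a)\mapsto(v,a\mathbin\triangle Z_v)$ is an automorphism of $G$. These maps and $\Aut T$ generate a transitive group.

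Two distinct vertices of $G$ have exactly two common neighbours if and only if they lie in the same fibre. So every automorphism of $G$ induces an automorphism of $T$. Suppose that the induced automorphism is trivial. The bipartite graph between two adjacent fibres has two components. If $Z$ is the set of edges of $T$ at which these components are swapped, then the automorphism is the one associated with $Z$ above. A non-empty $Z$ of this kind contains a double ray. Hence $G$ has infinite motion.

Consider the uniform $2$-colouring of $G$. The numbers of black vertices in the fibres form an independent colouring of $T$, which is distinguishing by Lemma~\ref{lem:free} and Proposition~\ref{prp:classes}. So almost surely every colour preserving automorphism comes from a set $Z$. Take a path in $T$ with $n$ inner vertices. If it lies in $Z$, then the colouring of each of the $n$ inner fibres is invariant under a prescribed involution without fixed points. This has probability $4^{-n}$. Only $3\cdot2^n$ such paths start at a given vertex, so almost surely $Z$ is empty. Thus the uniform $2$-colouring is distinguishing.

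For the second colouring, give one colour probability $0.9$, and distribute the remaining mass over $64$ further colours so that the entropy is $1$. This is possible by continuity. Each fibre is monochromatic with probability at least $0.9^4>1/2$, independently of the others. Site percolation on $T$ has critical probability $1/2$, so almost surely $T$ contains a double ray all of whose fibres are monochromatic. The automorphism associated with this double ray preserves the colouring. So the second colouring is not distinguishing, and hence not isomorphic to the first.
\end{proof}

\begin{rmk}
In this example the two colourings are told apart by their stabilisers. We do not know whether, without uniformly infinite motion, two independent colourings of equal entropy can be non-isomorphic although both are distinguishing.
\end{rmk}

\end{document}
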